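# Optimal regularity for λ₁ + λₙ = 0, and Hessian bounds for convex-plus-concave equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that viscosity solutions of $\lambda_1(D^2u)+\lambda_n(D^2u)=0$ are locally $C^{1,1}$, with an estimate independent of the dimension. For $n\ge3$ this is optimal, and the best previous result was Lipschitz continuity. The equation is not convex, concave or uniformly elliptic. The same method gives $C^{1,1}$ regularity for every rotation-invariant sum of a convex and a concave Lipschitz elliptic operator, provided each increases at a positive rate in the direction of the identity. If one summand is uniformly elliptic, solutions are twice differentiable at every point. We also show that $C^{1,1}$ regularity fails for general positive combinations of eigenvalues. For the associated two-player game, we raise the regularity exponent from any $\delta<1/2$ to any $\gamma<2$.

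## 1. Introduction

Let $n\ge2$. We write $\lambda_1(M)\le\dots\le\lambda_n(M)$ for the eigenvalues of a symmetric matrix $M$, and $\|M\|$ for its operator norm. All operators on symmetric matrices are assumed globally Lipschitz. *Elliptic* means nondecreasing, so degeneracy is allowed. *Solution* means continuous viscosity solution.

### Previous results

Consider
$$\sum_{i=1}^n\alpha_i\lambda_i(D^2u)=0,\qquad \alpha_i\ge0,\quad \sum_i\alpha_i=1, \tag{1}$$
and the dynamic programming principle of the associated game,
$$u^\varepsilon(x)=\sum_{j=1}^n\alpha_j\inf_{\dim S=j}\ \sup_{v\in S,\,|v|=1}\frac{u^\varepsilon(x+\varepsilon v)+u^\varepsilon(x-\varepsilon v)}2 . \tag{2}$$
The model case is $\lambda_1+\lambda_n=0$.

For $\alpha_1,\alpha_n>0$, Ferrari and Vitolo [FV] proved Hölder continuity for (1), and Ferrari and Galise [FG] obtained an explicit exponent, at most $1/2$. Blanc, Han, Parviainen and Ruosteenoja [BHPR] proved the interior estimate
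$$|u^\varepsilon(x)-u^\varepsilon(z)|\le C\|u^\varepsilon\|_\infty\big(|x-z|^\delta+\varepsilon^\delta\big),\qquad \delta<\tfrac12, \tag{3}$$
for (2). Recently Caneti and Ferrari [CF] showed that all solutions of (1) are locally Lipschitz if and only if $\alpha_1+\alpha_n>0$. To our knowledge, even $C^1$ regularity was open for the model equation when $n\ge3$.

Second derivatives are a problem even under uniform ellipticity. In dimensions $n\ge5$, rotation-invariant nonconvex equations can have solutions with discontinuous or unbounded Hessians [NTV, NV]. Positive results need special structure. Cabré and Caffarelli [CaC] treated the minimum of a convex and a concave operator, and Caffarelli and Yuan [CY] treated certain operators with partly convex level sets.

We study operators that have a **splitting**
$$F=G+H,\qquad G\text{ convex and elliptic},\quad H\text{ concave and elliptic}.$$
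These are the Isaacs operators of games in which each player controls a separate noise. For $G,H\in C^2$ with $G$ uniformly elliptic, Collins [Co] proved an a priori $C^{2,\beta}$ estimate for smooth solutions, with a constant depending on $\|D^2u\|_{L^\infty}$. Kovats [K] proved a priori $W^{2,p}$ estimates in a special diagonal case. Gutiérrez and Huang [GH] proved $C^{2,\beta}$ regularity outside a closed null set when one summand is uniformly elliptic and the other is $C^1$. None of these three results gives an interior $L^\infty$ bound for the Hessian.

### New results

**Theorem A.** *Suppose that $a=\min(\alpha_1,\alpha_n)>0$ and*
$$\sum_{i=1}^{n-1}|\alpha_{i+1}-\alpha_i|\le\alpha_1+\alpha_n. \tag{V}$$
*Then every bounded solution of (1) in $B_1$ is locally $C^{1,1}$, and*
$$\|D^2u\|_{L^\infty(B_{1/2})}\le C\|u\|_{L^\infty(B_1)},$$
*where $C$ depends only on $a$. If (V) is strict, $u$ is twice differentiable at every point. If some $\alpha_j$ vanishes, there is a solution that is not everywhere twice differentiable.*

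Condition (V) holds whenever the weights first decrease and then increase, in the weak sense. So $C^{1,1}$ is the exact regularity for every equation $\alpha_1\lambda_1+\alpha_n\lambda_n=0$ with $\alpha_1,\alpha_n>0$ and $n\ge3$. The hypothesis $a>0$ is necessary: $|x_1|$ solves (1) if $\alpha_n=0$, and $-|x_1|$ does if $\alpha_1=0$.

Linearity in the eigenvalues is not needed. Call an operator *rotation-invariant* if it depends only on the eigenvalues.

**Theorem B.** *Let $F=G+H$ be a splitting with $G$ and $H$ rotation-invariant. Suppose that for some $c>0$,*
$$G(M+tI)\ge G(M)+ct,\qquad H(M+tI)\ge H(M)+ct\qquad\text{for all $M$ and all }t\ge0 .$$
*Then every bounded solution of $F(D^2u)=0$ in $B_1$ is locally $C^{1,1}$, and*
$$\|D^2u\|_{L^\infty(B_{1/2})}\le C(G,H)\,\big(\|u\|_{L^\infty(B_1)}+1\big).$$

Under uniform ellipticity we obtain more, and need less symmetry.

**Theorem C.** *Let $F=G+H$ be a splitting with $G(0)=H(0)=0$, and let $\theta,\Theta>0$. Suppose that for all $M$ and all $P\ge0$,*
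$$F(M+P)-F(M)\le\Theta\operatorname{tr}P,\qquad E(M+P)-E(M)\ge\theta\operatorname{tr}P,$$
*where $E$ is a fixed one of $G,H$. Suppose also that for some $K\ge0$,*
$$G\ge-K\quad\text{on }\{F=0\}. \tag{S}$$
*Then every bounded solution of $F(D^2u)=0$ in $B_1$ is locally $C^{1,1}$, and*
$$\|D^2u\|_{L^\infty(B_{1/2})}\le C(n,\theta,\Theta)\,\big(\|u\|_{L^\infty(B_1)}+K\big).$$
*Moreover, $Du$ is differentiable at every point, so the equation holds pointwise everywhere. If $F\in C^2$, then $u$ is of class $C^{2,\beta}$ near every point, for some $\beta>0$.*

Condition (S) holds with $K=0$ if there are a matrix $A$ and numbers $b,b'\ge0$ with
$$G(M)\ge b\operatorname{tr}(AM),\qquad H(M)\le b'\operatorname{tr}(AM)\qquad\text{for all }M. \tag{4}$$
Indeed, on $\{F=0\}$ we have $G=-H$, and one of the two inequalities gives $G\ge0$. Thus (S) holds for
$$\sup_{A\in\mathcal A}\operatorname{tr}(AD^2u)+\inf_{A'\in\mathcal A'}\operatorname{tr}(A'D^2u)=0$$
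as soon as the two players have one control in common, up to a positive factor. It is also automatic when $G$ and $H$ are rotation-invariant: averaging their supporting linear functions at $0$ over the orthogonal group gives (4) with $A=I$.

Some condition such as (V) is needed in Theorem A, even when all the weights are positive.

**Theorem D.** *Let $n\ge5$, $1<\gamma<2$ and $\kappa\ge(3-\gamma)(6+\gamma)/(\gamma-1)$. The uniformly elliptic equation*
$$\Delta u+\kappa\sum_{i=3}^{n-2}\lambda_i(D^2u)=0 \tag{5}$$
*has a solution in $B_1$ that is not $C^{1,\beta}$ near the origin for any $\beta>\gamma-1$.*

So solutions of (5) are $C^{1,1}$ for $0\le\kappa\le1$, where (V) holds, but need not be for any $\kappa>8$.

Finally, we improve (3).

**Corollary E.** *Let the weights be as in Theorem A, and let $1<\gamma<2$ and $0<\varepsilon<1$. Suppose $|u^\varepsilon|\le1$ in $B_1$ and (2) holds in $B_{1-\varepsilon}$. For every $x\in B_{1/2}$ there is $p\in\mathbb R^n$ with $|p|\le C$ such that*
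$$|u^\varepsilon(z)-u^\varepsilon(x)-p\cdot(z-x)|\le C(|z-x|+\varepsilon)^\gamma\qquad(z\in B_1).$$
*The constant depends only on $n$, $\gamma$ and the weights.*

### Method

For smooth operators and smooth solutions, Collins [Co] observed that $G(D^2u)$ is a subsolution of the linearized equation. Our solutions are not smooth, so that computation is unavailable. We replace it with an exact statement: *the parabolic flow of $G$ preserves viscosity subsolutions of $G+H$* (Proposition 1).

The flow plays the role that linear averages play in the convex theory [CC, Chapter 6]. We bound its speed by doubling variables, in a version of the weak Bernstein method [B]. This gives $G(D^2u)\le C$ and, by symmetry, $H(D^2u)\ge-C$.

## 2. The flow of the convex part

We use two standard facts.

**(F1)** Let $E$ be elliptic and let $f$ be Lipschitz on $\mathbb R^n$. The problem $w_t=E(D^2w)$, $w(\cdot,0)=f$, has a solution that is uniformly continuous on $\mathbb R^n\times[0,\infty)$. Comparison holds between uniformly continuous subsolutions and supersolutions. See [CIL, GGIS].

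**(F2)** Let $G$ be convex and elliptic. If a continuous function satisfies $G(D^2u)\le m$, or $w_t\ge G(D^2w)$, in the viscosity sense, then its mollifications satisfy the same inequality classically. The same holds for $H(D^2u)\ge-m$ with $H$ concave and elliptic.

To see (F2), note that an inf-convolution satisfies the inequality almost everywhere and that the singular part of its Hessian is nonpositive. Jensen's inequality and ellipticity give the claim for its mollification. Then let the inf-convolution parameter tend to zero.

**Proposition 1.** *Let $F=G+H$ be a splitting. Let $f$ be Lipschitz, with $F(D^2f)\ge0$ in $\mathbb R^n$ in the viscosity sense. Let $w$ solve*
$$w_t=G(D^2w),\qquad w(\cdot,0)=f .$$
*Then $F(D^2w(\cdot,t))\ge0$ in the viscosity sense for every $t>0$.*

*Proof.* Let $\ell(M)=\operatorname{tr}(AM)+c$ be an affine function with $\ell\ge H$. For $P\ge0$ and $s>0$ we have $\ell(sP)\ge H(0)$, so $A\ge0$. Let
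$$P_hg(x)=\mathbb E\,g\big(x+\sqrt{2hA}\,\zeta\big),$$
where $\zeta$ is a standard Gaussian vector. This is the semigroup generated by $\operatorname{tr}(AD^2)$. We claim that
$$P_h[w(\cdot,t+h)]+ch\ \ge\ w(\cdot,t)\qquad(t,h\ge0). \tag{6}$$

Let $w^\delta$ be a space-time mollification of $w$ that uses only times in $(t,t+\delta)$. It is smooth on $\mathbb R^n\times[0,\infty)$, its derivatives of positive order are bounded, and $\eta_\delta:=\sup|w^\delta-w|\to0$. By (F2), $w^\delta_t\ge G(D^2w^\delta)$. Set
$$z(x,t,h)=P_h[w^\delta(\cdot,t+h)](x)+ch .$$
By Jensen's inequality,
$$z_t\ge G(D^2z),\qquad\text{and hence}\qquad z_h=z_t+\ell(D^2z)\ge F(D^2z).$$

We now apply comparison twice. First fix $t=0$ and regard $h$ as time. The function $f$ is a stationary subsolution of $z_h=F(D^2z)$, so $z(\cdot,0,h)\ge f-\eta_\delta$ for all $h$. Next fix $h$ and regard $t$ as time. Comparison with $w$ gives $z(\cdot,t,h)\ge w(\cdot,t)-\eta_\delta$. Letting $\delta\to0$ proves (6).

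Suppose that a smooth function $\varphi$ touches $w$ from above near $(x_0,t_0)$, with $t_0>0$. We may take $\varphi$ compactly supported. Since $w$ grows at most linearly, the Gaussian tails contribute $o(h)$, and (6) gives
$$P_h[\varphi(\cdot,t_0+h)](x_0)+ch\ge\varphi(x_0,t_0)-o(h).$$
Thus $\varphi_t+\ell(D^2\varphi)\ge0$ at $(x_0,t_0)$. The equation for $w$ gives $\varphi_t\le G(D^2\varphi)$ there. Taking the infimum over $\ell$, we get $F(D^2\varphi(x_0,t_0))\ge0$.

Finally, suppose that $w(\cdot,t_0)-\phi$ has a strict local maximum at $x_0$, with $\phi$ smooth. Then $w(x,t)-\phi(x)-k(t-t_0)^2$ has local maxima converging to $(x_0,t_0)$ as $k\to\infty$. Hence $F(D^2\phi(x_0))\ge0$. ∎

**Lemma 2.** *Let $f$ and $w$ be as above. If a quadratic polynomial $\phi$ touches $f$ from below near $x_0$, then*
$$\liminf_{t\to0}\frac{w(x_0,t)-f(x_0)}t\ge G(D^2\phi).$$
*If it touches from above, the upper limit is at most $G(D^2\phi)$. In particular, the quotient converges to $G(D^2f(x_0))$ wherever $f$ has a second-order Taylor expansion.*

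*Proof.* For large $R$ we have $f\ge\phi-R|x-x_0|^4$ on $\mathbb R^n$. Put $\rho=|x-x_0|^2+6\operatorname{Lip}(G)\,t$. Since $\|D^2(\rho^2)\|\le12\rho$, the function
$$\phi+t\,G(D^2\phi)-R\rho^2$$
is a classical subsolution of $w_t=G(D^2w)$. It lies below $w$ at $t=0$ and, on bounded time intervals, for large $|x|$. It therefore lies below $w$ everywhere. Evaluate at $x_0$ and let $t\to0$. The upper bound is symmetric. ∎

## 3. The main estimate

In this section $F=G+H$ is a splitting with $G(0)=H(0)=0$. We assume that for some $a>0$ and all $X\le Y$,
$$a\big[(\lambda_1+\lambda_n)(Y)-(\lambda_1+\lambda_n)(X)\big]\le F(Y)-F(X)\le\|Y-X\|. \tag{N}$$
This forces $a\le1/2$. It also implies that $F$, $G$ and $H$ are $1$-Lipschitz. No symmetry is assumed.

**Theorem 3.** *If $u$ is a bounded solution of $F(D^2u)=0$ in $B_1$, then*
$$G(D^2u)\le C\|u\|_{L^\infty(B_1)},\qquad H(D^2u)\ge-C\|u\|_{L^\infty(B_1)}$$
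*in $B_{1/2}$ in the viscosity sense, where $C$ depends only on $a$.*

The hypotheses are preserved when $(G,H)$ is replaced by $(s^{-1}G(s\,\cdot),s^{-1}H(s\,\cdot))$ with $s>0$. They are also preserved when $u$ is replaced by $-u$ and $(G,H)$ by $(-H(-\,\cdot),-G(-\,\cdot))$. So it suffices to assume that
$$F(D^2u)=0\ \text{ and }\ |u|\le1\quad\text{in }B_6, \tag{7}$$
and to prove $G(D^2u)\le C(a)$ near the origin.

The next two lemmas are variants of Lemma 3.1 and Theorem 1.1 of [CF]. We include their short proofs.

**Lemma 4.** *Let $m>0$. Suppose that $\|X\|\le m$ and*
$$X\xi\cdot\xi-Y\eta\cdot\eta\le m|\xi-\eta|^2\qquad\text{for all }\xi,\eta\in\mathbb R^n .$$
*Then $F(Y)-F(X)\ge\dfrac a{2m}\|X\|^2$.*

*Proof.* Taking $\xi=\eta+X\eta/(2m)$ gives
$$Y\ge X+\frac{X^2}m+\frac{X^3}{4m^2}-\frac{X^2}{4m}\ge X+\frac{X^2}{2m}.$$
The function $s+s^2/(2m)$ is increasing on $[-m,m]$. Hence $\lambda_i(Y)\ge\lambda_i(X)+\lambda_i(X)^2/(2m)$ for each $i$. Now use (N) and $\lambda_1(X)^2+\lambda_n(X)^2\ge\|X\|^2$. ∎

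**Lemma 5.** *Under (7), $u$ is Lipschitz in $B_3$ with constant $L=4000/a$.*

*Proof.* Fix $x_0\in B_3$ and let $\omega(r)=r-r^{3/2}/3$. It suffices to show that
$$u(x)-u(y)-L\omega(|x-y|)-2|x-x_0|^2\le0$$
when $|x-x_0|\le1$ and $|x-y|\le1$. A positive maximum would be attained at an interior point with $r=|x-y|>0$.

Let $Z$ be the Hessian of $L\omega(|\cdot|)$ at $x-y$. Then $\|Z\|\le L/r$, and the radial eigenvalue of $Z$ is $-L/(4\sqrt r)$. The theorem on sums [CIL, Theorem 3.2], with parameter $r/(4L)$, gives $X,Y$ such that
$$F(X+4I)\ge0\ge F(Y),\qquad X\ge-\frac{6L}rI,\qquad X\xi\cdot\xi-Y\eta\cdot\eta\le Z'(\xi-\eta)\cdot(\xi-\eta),$$
where $Z'=Z+\frac r{2L}Z^2$.

We have $X\le Z'\le\frac{3L}{2r}I$, and the radial eigenvalue of $Z'$ is at most $-L/(8\sqrt r)$. So $\|X\|\ge L/(8\sqrt r)$. Lemma 4 with $m=6L/r$ gives
$$4\ge F(Y)-F(X)\ge\frac{ar}{12L}\cdot\frac{L^2}{64r}=\frac{aL}{768}>4,$$
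a contradiction. ∎

*Proof of Theorem 3.* Assume (7). Define $f=\max(u,\,2|x|-3)$ in $B_3$, and $f=2|x|-3$ outside $B_3$. Then $f=u$ in $B_1$, $f=2|x|-3$ outside $B_2$, and $f$ is $L$-Lipschitz. Convex functions are subsolutions because $F(0)=0$. Hence $F(D^2f)\ge0$ in $\mathbb R^n$.

Let $w$ be the flow of Proposition 1, and put
$$\psi(y)=\frac N{(1-|y|^2)^2},\qquad N=\frac{145}a .$$
Direct differentiation gives $\|D^2\psi\|\le24\psi^2/N$ in $B_1$.

Fix $\tau>0$. We claim that
$$\Phi(x,y,t):=w(x,t)-u(y)-t\psi(y)-\frac{|x-y|^2}{2\tau}\le\frac{L^2\tau}2 \tag{8}$$
on $\mathbb R^n\times B_1\times[0,\tau)$. This holds at $t=0$, since $f$ is $L$-Lipschitz.

Suppose (8) fails. Then for small $\sigma>0$ the supremum of $\Phi-\sigma/(\tau-t)$ exceeds $L^2\tau/2$. Along a maximizing sequence, $x$ stays bounded and $t$ stays away from $\tau$. By uniform continuity of $w$, $t$ also stays away from $0$. Therefore $y$ stays away from $\partial B_1$, and the supremum is attained at an interior point $(\hat x,\hat y,\hat t)$.

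Apply the parabolic theorem on sums [CIL, Theorem 8.3] to $w$ and $-(u+t\psi)$. Its boundedness hypothesis on time derivatives holds, because $w$ is a subsolution of $w_t=G(D^2w)$ and $u+t\psi$ is affine in $t$. We obtain
$$(b,q,X)\in\overline{\mathcal P}^{2,+}w(\hat x,\hat t),\qquad (b',q,Y)\in\overline{\mathcal P}^{2,-}(u+t\psi)(\hat y,\hat t),$$
with $b\ge b'=\psi(\hat y)$ and
$$-\frac3\tau I\le\begin{pmatrix}X&0\\0&-Y\end{pmatrix}\le\frac3\tau\begin{pmatrix}I&-I\\-I&I\end{pmatrix}.$$

The equation for $w$ gives
$$\psi(\hat y)\le b\le G(X)\le\|X\|.$$
Parabolic jets restrict to jets of time slices. So Proposition 1 and the equation for $u$ give
$$F(X)\ge0,\qquad F\big(Y-\hat t\,D^2\psi(\hat y)\big)\le0 .$$
By Lemma 4 with $m=3/\tau$,
$$\frac{a\tau}6\psi(\hat y)^2\le F(Y)-F(X)\le\tau\|D^2\psi(\hat y)\|\le\frac{24\tau}N\psi(\hat y)^2 .$$
This contradicts the choice of $N$ and proves (8).

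Taking $x=y$ and letting $t\to\tau$ in (8), we find
$$\frac{w(x,\tau)-u(x)}\tau\le\frac{L^2}2+\psi(x)\qquad(x\in B_1,\ \tau>0). \tag{9}$$
By Lemma 2, $G(D^2u)\le L^2/2+\psi$ in $B_1$ in the viscosity sense. ∎

## 4. Proof of Theorem C

Replacing $u$ by $-u$ as in Section 3 preserves (S), so we may assume $E=G$. After dividing the equation by $n\Theta$, and renaming $\theta$, $\Theta$ and $K$ accordingly, (N) holds with $a=\theta$. For each vector $e$ with $|e|\le1$, the operators
$$G_e(M)=G(M)-\theta\,Me\cdot e,\qquad H_e(M)=H(M)+\theta\,Me\cdot e$$
form another splitting of $F$. Theorem 3 applies to all of them.

**The Hessian bound.** Since $F$ is uniformly elliptic, $u$ has a second-order Taylor expansion almost everywhere [CCKS]. Let $M$ be the Hessian at such a point of $B_{1/2}$. Then $F(M)=0$ and $G_e(M)\le C\|u\|_\infty$. By (S),
$$\theta\,Me\cdot e=G(M)-G_e(M)\ge-K-C\|u\|_\infty .$$
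Uniform ellipticity and $F(M)=0$ give $\theta\operatorname{tr}M^+\le\Theta\operatorname{tr}M^-$. Hence
$$\|M\|\le R:=C(\|u\|_\infty+K).$$

We must pass from this almost-everywhere bound to $C^{1,1}$ regularity. Suppose $\phi$ is quadratic and $u-\phi$ has a strict local maximum in $B_{1/2}$. The function $u-\phi$ is a subsolution of a Pucci equation with constant right-hand side. By the Alexandrov–Bakelman–Pucci estimate [CC, Theorem 3.2], its upper contact set in a small ball has positive measure. At almost every contact point,
$$-RI\le D^2u\le D^2\phi .$$
Thus $\lambda_1(D^2u)\ge-R$ in the viscosity sense. Symmetrically, $\lambda_n(D^2u)\le R$. By (F2), the mollifications of $u$ have Hessians bounded by $R$. This proves the estimate.

**Twice differentiability.** Translate and rescale so that the point in question is $0$ and (7) holds. Fix $e$, let $w$ be the flow from Section 3 for the splitting $(G_e,H_e)$, and set
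$$v_t=\frac{w(\cdot,t)-u}t,\qquad \mu_e=G_e(D^2u)\in L^\infty(B_1).$$
By Proposition 1 and [CC, Theorem 5.3], each $v_t$ is a subsolution of a fixed homogeneous Pucci equation in $B_1$. By (9), $v_t\le C$ in $B_{1/2}$. By Lemma 2, $v_t\to\mu_e$ almost everywhere in $B_1$.

Choose $t_k\to0$ so that
$$m_j=\lim_{k\to\infty}\ \sup_{B_{2^{-j}}}v_{t_k}$$
exists for every $j\ge1$. The sequence $m_j$ is nonincreasing and bounded below by $\operatorname{ess\,inf}\mu_e$. So it has a finite limit $m_\infty$.

Apply the weak Harnack inequality [CC, Theorem 4.8] to $\sup_{B_{2^{-j}}}v_{t_k}-v_{t_k}$, and use Fatou's lemma. For some fixed $p_0>0$,
$$\frac1{|B_{2^{-j-1}}|}\int_{B_{2^{-j-1}}}|m_j-\mu_e|^{p_0}\le C(m_j-m_{j+1})^{p_0}\longrightarrow0 .$$
Since $\mu_e$ is bounded, the mean of $|\mu_e-m_\infty|$ over $B_r$ tends to zero as $r\to0$.

Now $\theta\,D^2u\,e\cdot e=\mu_0-\mu_e$. Using finitely many $e$ and polarizing, we find a matrix $M_0$ such that the mean of $\|D^2u-M_0\|$ over $B_r$ tends to zero. The maps
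$$x\mapsto\frac{Du(rx)-Du(0)}r$$
are uniformly Lipschitz in $B_1$ and vanish at $0$. Their derivatives converge to $M_0$ in $L^1$, so the maps converge uniformly to $M_0x$. Thus $Du$ is differentiable at $0$, and the viscosity inequalities give $F(M_0)=0$.

**The case $F\in C^2$.** Let $Q$ be the second-order Taylor polynomial of $u$ at $0$. The functions $\tilde u(x)=r^{-2}(u-Q)(rx)$ solve $F(M_0+D^2\tilde u)=0$ and tend uniformly to zero in $B_1$ as $r\to0$. Savin's theorem [S] states that sufficiently small solutions of a $C^2$ uniformly elliptic equation that admits the zero solution are $C^{2,\beta}$ in $B_{1/2}$. Applying it for small $r$ finishes the proof. ∎

## 5. Proofs of Theorems A and B

By Theorem 3 and (F2), the Hessians of the mollifications of $u$ lie in the set
$$\mathcal K_m=\{M:\ G(M)\le m,\ H(M)\ge-m\},\qquad m=C(a)\|u\|_\infty,$$
on compact subsets of $B_{1/2}$. So it suffices to verify the hypotheses of Section 3 and to bound $\mathcal K_m$.

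We use an elementary inequality. If $r_1\le\dots\le r_n$ and $\sum r_i=0$, then
$$\sum_ir_i\lambda_i\ge\min(-r_1,r_n)\,(\lambda_n-\lambda_1). \tag{10}$$
Indeed, choose $k$ with $r_i\le0$ for $i\le k$ and $r_i\ge0$ for $i>k$. All terms of $\sum r_i(\lambda_i-\lambda_k)$ are nonnegative. Keeping the first and the last gives (10).

### Proof of Theorem A

Put $d_j=\alpha_{j+1}-\alpha_j$. Since $\sum d_j=\alpha_n-\alpha_1$, condition (V) is equivalent to $\sum d_j^+\le\alpha_n$, and also to $\sum d_j^-\le\alpha_1$. Define
$$p_i=\sum_{j<i}d_j^+,\quad q_i=\alpha_1-\sum_{j<i}d_j^-\quad(i<n),\qquad p_n=\alpha_n,\quad q_n=0 .$$
Then $\alpha_i=p_i+q_i$, and
$$0=p_1\le\dots\le p_n=\alpha_n,\qquad\alpha_1=q_1\ge\dots\ge q_n=0 .$$
The sum of the $k$ largest eigenvalues is convex, and the sum of the $k$ smallest is concave. So $G=\sum p_i\lambda_i$ and $H=\sum q_i\lambda_i$ form a splitting. Condition (N) follows from the monotonicity of each $\lambda_i$.

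The sums $\bar p=\sum p_i$ and $\bar q=\sum q_i$ lie in $[a,1]$. For $M\in\mathcal K_m$, apply (10) with $r_i=p_i/\bar p-q_i/\bar q$:
$$a(\lambda_n-\lambda_1)\le\frac{G(M)}{\bar p}-\frac{H(M)}{\bar q}\le\frac{2m}a .$$
Also $\lambda_1\le G(M)/\bar p\le m/a$ and $\lambda_n\ge H(M)/\bar q\ge-m/a$. Thus $\|M\|\le3m/a^2$, which proves the estimate.

If (V) is strict, then $\theta=\alpha_n-\sum d_j^+>0$. In this case take instead $p_i=\theta+\sum_{j<i}d_j^+$ and $q_i=\alpha_i-p_i$ for all $i$. Again $p$ is nondecreasing, and $q$ is nonincreasing with $q_n=0$. Now $G$ is uniformly elliptic, and (S) holds by rotation invariance. Theorem C gives twice differentiability everywhere.

Finally, suppose $\alpha_j=0$. Put $c_i=i-\sum_kk\alpha_k$ and
$$u(x)=\frac12\sum_ic_ix_i^2+\frac14x_j|x_j| .$$
A mollification of $u$ has a diagonal Hessian. Its entries are the $c_i$, except that the $j$th lies in $[c_j-\frac12,c_j+\frac12]$. The entries remain in increasing order, so the mollification solves (1). By stability $u$ solves (1), and it is not twice differentiable on $\{x_j=0\}$. ∎

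### Proof of Theorem B

Choose $t_0$ with $F(t_0I)=0$ and subtract $t_0|x|^2/2$ from $u$. After shifting $G$ and $H$ accordingly and dividing by a constant, we may assume that $G(0)=H(0)=0$ and that $F$ is $1$-Lipschitz.

Write $G(M)=g(\lambda(M))$ and $H(M)=h(\lambda(M))$, where $g$ and $h$ are the restrictions to diagonal matrices. The function $g$ is symmetric, convex and nondecreasing. Every subgradient $p$ of $g$ satisfies $p_i\ge0$ and $\sum p_i\ge c$.

The Legendre transform $g^*$ is also symmetric. By the rearrangement inequality, a subgradient at the ordered vector $\lambda(X)$ can therefore be chosen nondecreasing. Then $p_n\ge c/n$, and for $X\le Y$,
$$G(Y)-G(X)\ge p\cdot\big(\lambda(Y)-\lambda(X)\big)\ge\frac cn\big(\lambda_n(Y)-\lambda_n(X)\big).$$
Applying this to $-H(-\,\cdot)$ gives $H(Y)-H(X)\ge\frac cn(\lambda_1(Y)-\lambda_1(X))$. So (N) holds with $a=c/n$.

Next, (4) holds with $A=I$ and $b,b'\ge c/n$. Hence $|\operatorname{tr}M|\le nm/c$ on $\mathcal K_m$.

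Suppose first that all subgradients of $g$ and all supergradients of $h$ are multiples of $(1,\dots,1)$. Then $F$ is a strictly increasing function of the trace, so $u$ is harmonic and the estimate is classical.

Otherwise, by symmetry we may assume that $g$ has a subgradient $p$ whose entries are not all equal. Arrange them in nondecreasing order. For $M\in\mathcal K_m$,
$$p\cdot\lambda(M)\le G(M)+g^*(p)\le m+g^*(p),\qquad g^*(p)<\infty .$$
Apply (10) with $r_i=p_i-\frac1n\sum_kp_k$. With the trace bound, this gives $\lambda_n-\lambda_1\le C(m+1)$, and then $\|M\|\le C(m+1)$. ∎

## 6. Proof of Theorem D

We use Cartan's cubic, as do [NTV, NV]. There an operator is constructed to fit a given singular function. Here the operator is prescribed, and the cubic supplies a barrier.

Identify $\mathbb R^5$ with the space $V$ of traceless symmetric $3\times3$ matrices, with the Frobenius norm. The group $O(3)$ acts isometrically on $V$ by conjugation, and no nonzero linear function is invariant. In particular $\det$ is harmonic, since its Laplacian is linear and invariant.

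On the plane $\Pi$ of diagonal matrices, use the polar coordinates $(r,s)$ in which the entries are $-\sqrt{2/3}\,r\sin(s+2\pi k/3)$, $k=0,1,2$. For a suitable constant $c_0>0$,
$$\phi(x):=c_0|x|^{\gamma-3}\det x=r^\gamma\sin3s\quad\text{on }\Pi .$$
Since $\det$ is a harmonic cubic on $\mathbb R^5$,
$$\Delta\phi=-(3-\gamma)(6+\gamma)\,\frac{\phi}{|x|^2}. \tag{11}$$

**Claim.** *Where $\det x>0$, there is a three-dimensional subspace of $V$ on which $D^2\phi\ge(\gamma-1)\phi/|x|^2$.*

Two diagonal entries coincide on each of the three lines $s=\sigma$, with $\sigma\in\{-\pi/6,\pi/6,\pi/2\}$. By invariance and continuity, it suffices to consider $x\in\Pi$ with $0<s<\pi/6$.

Consider the line on which entries $i$ and $j$ coincide. Let $\nu\in\Pi$ be a unit normal to it, and let $E_\sigma$ be the unit symmetric matrix supported in positions $(i,j)$ and $(j,i)$. Conjugation by diagonal sign matrices shows that $D^2\phi(x)$ is block diagonal with respect to $\Pi$ and the three lines $\mathbb RE_\sigma$.

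Rotations of the $(i,j)$ coordinate plane rotate $\operatorname{span}(\nu,E_\sigma)$ and fix the line $s=\sigma$. Therefore
$$D^2\phi(x)[E_\sigma,E_\sigma]=\frac{\partial_\nu\phi}{\langle x,\nu\rangle}=r^{\gamma-2}\big(\gamma\sin3s+3\cos3s\,\cot(s-\sigma)\big).$$
For $\sigma=-\pi/6$, the bracket is at least $\gamma\sin3s$. For $\sigma=\pi/2$, it is at least $(\gamma-1)\sin3s$, because $3\tan s\le\tan3s$. In the radial direction, $\phi_{rr}=\gamma(\gamma-1)r^{\gamma-2}\sin3s$. These three directions prove the claim.

Now regard $\phi$ as a function of $(x,y)\in V\times\mathbb R^{n-5}$ that does not depend on $y$. Where $\det x>0$, the claim and the min-max principle give
$$\lambda_3(D^2\phi)\ge0,\qquad\lambda_{n-2}(D^2\phi)\ge(\gamma-1)\frac{\phi}{|x|^2}.$$
By (11) and the choice of $\kappa$, $\phi$ is a subsolution of (5) in $\{\det x>0\}$.

Let $u\in C(\overline B_1)$ be the unique solution of the uniformly elliptic equation (5) with $u=\phi$ on $\partial B_1$. The operator is odd and rotation-invariant. By uniqueness, $u$ is invariant under conjugation of $x$, and $u(-x,y)=-u(x,y)$.

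If $\det x=0$, the eigenvalues of $x$ have the form $t,0,-t$, so $x$ is conjugate to $-x$. Hence $u=0=\phi$ on $\{\det x=0\}$. Comparison gives
$$u\ge\phi\quad\text{in }B_1\cap\{\det x>0\}.$$
Suppose that $u$ were $C^{1,\beta}$ near $0$. We have $u(0)=0$, and invariance gives $D_xu(0)=0$. So $|u(x,0)|\le C|x|^{1+\beta}$. But $u(x,0)\ge|x|^\gamma$ on the ray $s=\pi/6$. Thus $\beta\le\gamma-1$. ∎

## 7. Proof of Corollary E

By Theorem A and interpolation, there is a constant $C_0$ with the following property. If $u$ solves (1) in $B_1$ and $|u|\le1$, its tangent affine function $\ell$ at $0$ satisfies $|D\ell|\le C_0$ and $|u-\ell|\le C_0|x|^2$ in $B_{1/2}$. Fix $\rho\in(0,1/2)$ with $C_0\rho^2\le\rho^\gamma/2$.

**Claim.** *There is $\varepsilon_0>0$ such that, if $\varepsilon\le\varepsilon_0$ and $u^\varepsilon$ is as in the corollary, then some affine $\ell$ satisfies $|D\ell|\le C_0$ and $|u^\varepsilon-\ell|\le\rho^\gamma$ in $B_\rho$.*

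Otherwise take counterexamples with $\varepsilon\to0$. By (3) and the Arzelà–Ascoli argument, a subsequence converges locally uniformly to a continuous function $u$.

The right side of (2) is monotone in $u^\varepsilon$ and commutes with adding constants. For smooth $\varphi$ it equals
$$\varphi+\frac{\varepsilon^2}2\sum_j\alpha_j\lambda_j(D^2\varphi)+o(\varepsilon^2),$$
locally uniformly. Evaluating (2) at points where $u^\varepsilon-\varphi$ is within $\varepsilon^3$ of its local supremum or infimum shows that $u$ solves (1). The tangent affine function of $u$ then satisfies the claim for small $\varepsilon$ in the subsequence, a contradiction.

It suffices to prove the corollary at $x=0$. Indeed, we can rescale $B_{1/2}(x)$ to $B_1$, and for $|z-x|\ge1/2$ the estimate follows from $|p|\le C$.

Equation (2) is preserved by adding affine functions, by multiplying by positive constants, and by dilations with the corresponding change of step size. Start with $\ell_0=0$. As long as $\varepsilon\le\varepsilon_0\rho^k$, apply the claim to $\rho^{-k\gamma}(u^\varepsilon-\ell_k)(\rho^k\,\cdot)$. This gives an affine function $\ell_{k+1}$ with
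$$|u^\varepsilon-\ell_{k+1}|\le\rho^{(k+1)\gamma}\ \text{ in }B_{\rho^{k+1}},\qquad|D\ell_{k+1}-D\ell_k|\le C_0\rho^{k(\gamma-1)}.$$

Let $m\ge0$ be the first index with $\varepsilon>\varepsilon_0\rho^m$, and put $p=D\ell_m$. Then $|p-D\ell_k|\le C\rho^{k(\gamma-1)}$ for $k\le m$, and in particular $|p|\le C$. Given $z\in B_1$, take the largest $k\le m$ with $|z|<\rho^k$. Then $\rho^k\le C(|z|+\varepsilon)$, and
$$|u^\varepsilon(z)-u^\varepsilon(0)-p\cdot z|\le2\rho^{k\gamma}+|p-D\ell_k|\,|z|\le C\rho^{k\gamma}\le C(|z|+\varepsilon)^\gamma .\qquad∎$$

## 8. Remaining questions

We have not determined the exact set of weights for which $C^{1,1}$ regularity holds. For (5), the range $1<\kappa\le8$ is undecided.

In dimension three, every equation (1) with $\alpha_1,\alpha_3>0$ either satisfies (V) or is uniformly elliptic, so its solutions are $C^{1,\beta}$. For $n\ge4$, we do not know whether solutions are $C^1$ when $\alpha_1,\alpha_n>0$, some weight vanishes and (V) fails.

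We also do not know whether (S) can be removed from Theorem C, or whether the Hessian there is continuous for nonsmooth $F$.
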